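\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tI}{\widetilde I_h}
\newcommand{\tK}{\widetilde K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Sharp error bounds for Dziuk's method]{Sharp maximum-norm error bounds for Dziuk's semidiscrete finite element method for mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dziuk's method for mean curvature flow of closed surfaces in $\R^3$ is known to converge for finite elements of degree $k\ge3$. We prove convergence for every $k\ge2$, in any dimension and codimension, and determine the exact rates. The distance between the numerical and exact surfaces is $O(h^{k+1})$ and the error of the flow map is $O(h^k)$. Both bounds hold in the maximum norm, without logarithmic factors. Matching lower bounds show that neither can be improved; in particular, the flow map does not in general converge with the interpolation order $k+1$. For $k=1$ the theorem fails, already for the circle.
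\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\ge1$, and let $X:M\times[0,T]\to\R^m$, $m>d$, be a smooth family of immersions solving the mean curvature flow equation
\begin{equation}\label{mcf}
\partial_tX=\Delta_gX ,
\end{equation}
where $g=g(t)$ is the metric induced by $X(\cdot,t)$. In the basic case $M=\Gamma^0$ is a closed surface in $\R^3$, $X(\cdot,0)={\rm id}$, and $X$ is the flow map of the surfaces $\Gamma(t)=X(M,t)$.

Dziuk's method \cite{Dz90} is the Galerkin discretization of \eqref{mcf}. It produces a finite element flow map $X_h$ of degree $k$ and surfaces $\Gamma_h(t)=X_h(M,t)$. Its analysis is difficult because \eqref{mcf} has no diffusion in the tangential directions. For curves, error estimates were obtained in \cite{Dz94} for linear elements with mass lumping, in \cite{Li20} for $k\ge3$, and in \cite{Bai26} for a stabilized scheme with linear elements. The first result for closed surfaces in $\R^3$ is due to B.~Li \cite{Li21}, with a correction in \cite{BL23}. It states that, for $k\ge6$, the error of the flow map is $O(h^{k-1})$ in $L^2$ and $O(h^{k-2})$ at the nodes. Bai \& Li \cite{BL24} then treated $k\ge3$, including time discretization. They estimate the distance from the numerical surface to its projection onto the exact one, and obtain the spatial order $k$ in energy norms.

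More is known for other algorithms. The method of Kov\'acs, Li \& Lubich \cite{KLL}, which also evolves the normal vector and the mean curvature, was extended to higher codimension in \cite{BK}, and optimal $L^2$ estimates for this formulation were proved in \cite{LT}. A scheme based on DeTurck's trick is analyzed in \cite{DS} for $k\ge2$, and the Barrett--Garcke--N\"urnberg method in \cite{YL} for $k\ge6$. These results do not apply to Dziuk's method, for which lower degrees and higher codimension were posed as open problems in \cite{Li21}.

In this paper we prove, for all $k\ge2$ and all $m>d\ge1$, that
\begin{equation}\label{intro}
\|X_h(\cdot,t)-X(\cdot,t)\|_{L^\infty}\le Ch^k,
\qquad
\dist_{\rm Hausdorff}\big(\Gamma_h(t),\Gamma(t)\big)\le Ch^{k+1}
\end{equation}
on $[0,T]$. The first bound gains two orders over the nodal estimate of \cite{Li21}. We also show that both exponents are sharp, for every $k\ge2$ and $d\ge2$, and that the statement is false for $k=1$.

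We briefly describe the ideas. Following the projection approach of \cite{BL24}, we separate the shape of $\Gamma_h(t)$ from its parametrization. We write
\[
X_h=(X+u)\circ\Phi ,
\]
where $u$ is a normal field and $\Phi(\cdot,t)$ is a homeomorphism of $M$. Up to quadratic terms, $u$ satisfies a linear parabolic equation tested with finite element functions on the mesh moved by $\Phi$. Let $\eps=h^k+\|X_h-X\|_{L^\infty}$. For $k\ge2$, the interpolation error of $u$ on the moved mesh is $O(h\eps)$, which is \emph{linear} in $\eps$. Our key estimate is
\begin{equation}\label{intro2}
\|u\|_{L^\infty}+h\|\nabla u\|_{L^\infty}\le Ch\eps .
\end{equation}
Tangential test functions then give $|\partial_t\Phi|\le C\eps$, and Gronwall's inequality yields \eqref{intro}. A logarithm in \eqref{intro2} would turn into a negative power of $h$ in this last step. To avoid it we use weighted norms in the spirit of Nitsche \cite{Ni} and a regularized Green's function as in \cite{STW}. The lower bound comes from a test function that oscillates on the scale of the mesh. It detects a tangential drift of the nodes that lowers the Dirichlet energy of $u$.

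The results are stated in Section \ref{s:main}. The upper bounds are proved in Section \ref{s:proof}, with the proof of \eqref{intro2} deferred to Section \ref{s:key}. Sections \ref{s:lower} and \ref{s:k1} contain the lower bounds and the counterexample for $k=1$.

\section{The main results}\label{s:main}

\subsection{Basic notions and notation}
We write $g_{ij}=\partial_iX\cdot\partial_jX$, raise indices with $g$, and sum over repeated indices. Let $P=P(x,t)$ be the orthogonal projection of $\R^m$ onto the span of the $\partial_iX$, and let $Q=I-P$. The second fundamental form is $A_{ij}=Q\partial_i\partial_jX$, and $H=g^{ij}A_{ij}=\partial_tX$ is the mean curvature \emph{vector}. The area element satisfies $\partial_t\!\dd\mu=-|H|^2\dd\mu$, and we set $(f,\varphi)=\int_Mf\cdot\varphi\dd\mu$. Distances and balls in $M$ refer to $g(0)$.

A map $u:M\to\R^m$ is a \emph{normal field} if $Pu=0$. We write $\nabla^\perp u=Q\nabla u$, and $\Delta^\perp$ is the associated Laplacian. Differentiating the relation $Pu=0$ gives
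\begin{equation}\label{normal}
\partial_iu\cdot\partial_jX=-A_{ij}\cdot u,\qquad |P\nabla u|+|P\partial_tu|\le C|u| .
\end{equation}
The constants $C,c>0$ may depend on $X$, $T$, $k$ and the constants in \eqref{mesh} below, but not on $h$ or $t$. We abbreviate $\|\cdot\|_\infty=\|\cdot\|_{L^\infty(M)}$, and write
\[
f=O_1(\lambda)\quad\text{if}\quad |f|+h|\nabla f|\le C\lambda\ \text{ almost everywhere}.
\]

\subsection{Triangulation and finite element spaces}
Let $\widehat K$ be the unit simplex in $\R^d$. A family of conforming triangulations of $M$ is \emph{admissible} if each element $K$ is the image of a diffeomorphism $F_K:h\widehat K\to K$, the transition maps on common faces are affine, and, in a fixed finite atlas,
\begin{equation}\label{mesh}
|(DF_K)^{-1}|\le C,\qquad |D^jF_K|\le C_j\quad(j\ge1).
\end{equation}
Such a family is shape regular and quasi-uniform. The finite element space is
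\[
S_h=\{\psi\in C(M;\R^m):\ \psi\circ F_K\text{ is a polynomial of degree}\le k\text{ for all }K\},
\]
and $I_h$ is the Lagrange interpolation operator.

Suppose that $M=\Gamma^0\subset\R^m$, with closest point projection $\pi^0$. We call an admissible family \emph{standard} if $F_K=\pi^0\circ\Lambda_K$, where $\Lambda_K$ is an affine map onto a flat simplex with vertices on $\Gamma^0$. Then $(I_h{\rm id})(M)$ is the usual interpolated surface of degree $k$; see \cite{De}. In \cite{Li21}, functions are lifted from this curved surface. That corresponds to the element maps $\pi^0\circ(I_h{\rm id})\circ F_K$, which are also admissible and have the same nodes.

\subsection{The main results}
Call $X_h\in S_h$ \emph{regular} if it is an immersion on every closed element, and let $g_h$ and $\mathrm d\mu_h$ be its metric and area element. Dziuk's semidiscrete method seeks regular maps $X_h(\cdot,t)\in S_h$ with $X_h(\cdot,0)=I_hX(\cdot,0)$ and
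\begin{equation}\label{fem}
\int_M\partial_tX_h\cdot\psi\dd\mu_h+\int_Mg_h^{ij}\,\partial_iX_h\cdot\partial_j\psi\dd\mu_h=0
\qquad\forall\,\psi\in S_h .
\end{equation}
This is the system $\mathbf M(\mathbf x)\dot{\mathbf x}+\mathbf A(\mathbf x)\mathbf x=0$ of \cite{Li21} for the nodal vector $\mathbf x$, with the integrals pulled back to $M$. It is a smooth ordinary differential equation on the open set of regular maps.

\begin{theorem}\label{T1}
Let $k\ge2$ and $m>d\ge1$. Let $X$ be a smooth family of immersions solving \eqref{mcf} on $[0,T]$, and let the triangulations be admissible. There is $h_0>0$ such that, for $h\le h_0$, problem \eqref{fem} has a unique solution on $[0,T]$, and for all $t\in[0,T]$
\begin{align}
\|X_h-X\|_\infty+h\|\nabla(X_h-X)\|_\infty&\le C(t+h)h^k,\label{E1}\\
\|P\partial_tX_h\|_\infty+h\|\partial_t(X_h-X)\|_\infty&\le Ch^k.\label{E2}
\end{align}
Moreover, $X_h=(X+u)\circ\Phi$, where $\Phi(\cdot,t)$ is a bi-Lipschitz homeomorphism of $M$ and $u(\cdot,t)$ is a normal field with
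\begin{equation}\label{E3}
\|u\|_\infty+h\|\nabla u\|_\infty\le Ch^{k+1}.
\end{equation}
In particular, the Hausdorff distance between $\Gamma_h(t)$ and $\Gamma(t)$ is at most $Ch^{k+1}$.
\end{theorem}

For the lower bounds, let $\Gamma^0\subset\R^{d+1}$ be a closed hypersurface with unit normal $n_0$ at a point $p_0$. Define a homogeneous polynomial of degree $k+1$ on $T_{p_0}\Gamma^0$ by
\[
\cC(v)=\frac1{(k+1)!}\,n_0\cdot D^{k+1}\pi^0(p_0)[v,\dots,v].
\]

\begin{theorem}\label{T2}
Let $k\ge2$, $d\ge2$, $M=\Gamma^0$ and $X(\cdot,0)={\rm id}$. Assume that at some point $p_0\in\Gamma^0$ the mean curvature vanishes, the second fundamental form is nondegenerate, and $\cC\not\equiv0$. Then for every standard family of triangulations there are $c,T_0,h_0>0$ such that, for $0\le t\le T_0$ and $h\le h_0$,
\begin{gather}
\|u\|_{L^2}\ge ch^{k+1},\qquad\|\nabla u\|_{L^2}\ge ch^k,\label{L1}\\
\|X_h-X\|_{L^2}\ge c(t+h)h^k,\qquad\|X_h-X\|_{H^1}\ge c(t+h)h^{k-1}.\label{L2}
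\end{gather}
\end{theorem}

Thus \eqref{E1} and \eqref{E3} cannot be improved, even if $L^\infty$ is replaced by $L^2$. For fixed $t\in(0,T_0]$ the maximal nodal error is exactly of order $h^k$. The same examples work in higher codimension, because the numerical solution stays in $\R^{d+1}\times\{0\}$.

\begin{remark}
Every closed hypersurface with $d\ge2$ whose mean curvature has a zero $p_0$ satisfies the hypothesis after an arbitrarily small smooth perturbation. Write it near $p_0$ as the graph of $f$ over $T_{p_0}\Gamma^0$. Adding a suitable small trace-free quadratic form to $f$ makes the second fundamental form nondegenerate. Next, $n_0\cdot(\pi^0(p_0+v)-p_0)=f(x)$, where $x+f(x)\nabla f(x)=v$. So adding a homogeneous polynomial of degree $k+1$ to $f$ adds the same polynomial to $\cC$, and leaves the curvature at $p_0$ unchanged.
\end{remark}

The condition $k\ge2$ cannot be dropped from Theorem \ref{T1}.

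\begin{theorem}\label{T3}
Let $k=1$, let $\Gamma^0$ be the unit circle in $\R^2$, and let $0<T<\frac12$. There is a standard family of triangulations such that, for all small $h$ in the family, an edge of $\Gamma_h(t)$ shrinks to a point before time $T$.
\end{theorem}

\section{Proof of Theorem \ref{T1}}\label{s:proof}

In Sections \ref{s:proof}--\ref{s:lower}, $k\ge2$ and $h$ is sufficiently small.

\subsection{Preliminaries}
For $y$ near $X(p,t)$, let $\pi(y,t)$ be the point of $M$ near $p$ whose image under $X(\cdot,t)$ is closest to $y$. For an immersion this depends on the sheet through $p$. A single smooth branch, with uniformly bounded derivatives, serves for all $p$ in a ball of fixed radius, and hence on each element. While $X_h$ is close to $X$, we set
\[
e=X_h-X,\qquad\Phi(p,t)=\pi(X_h(p,t),t),\qquad U=X_h-X\circ\Phi,
\]
where compositions are taken at fixed time, and
\[
\eps(t)=h^k+\sup_{s\le t}\|e(s)\|_\infty,\qquad
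\sigma(t)=\eps(t)+h^{-1}\sup_{s\le t}\|U(s)\|_\infty .
\]
Since $|U|\le|e|$ and $\|e(0)\|_\infty\le Ch^{k+1}$, we have $\sigma(0)\le Ch^k$. Let $t^*\in(0,T]$ be the supremum of the times up to which the solution exists and
\begin{equation}\label{boot}
\sigma(t)\le h^{k-1/4}.
\end{equation}
We work at times $t<t^*$, with constants independent of $t^*$. Since $k\ge2$,
\begin{equation}\label{boot2}
\sigma^2\le h^{k+1}\le h\eps\le h\sigma .
\end{equation}

The decomposition $e=I_he+(I_hX-X)$ and the inverse inequality give
\begin{equation}\label{grade}
\|\nabla e\|_\infty\le C(h^{-1}\|e\|_\infty+h^k)\le Ch^{3/4}.
\end{equation}
In charts, $\Phi-{\rm id}$ is therefore $O(h^{3/4})$ in the Lipschitz norm. So $\Phi(\cdot,t)$ is uniformly bi-Lipschitz on balls of fixed radius and moves points by $o(1)$. It is thus injective, with open and closed image, and is a uniformly bi-Lipschitz homeomorphism of $M$. The field $u=U\circ\Phi^{-1}$ is normal, and $X_h=(X+u)\circ\Phi$. Define
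\[
w=(\partial_tX_h)\circ\Phi^{-1}-H,\qquad b=(\partial_t\Phi)\circ\Phi^{-1}.
\]
The function $u$ is locally Lipschitz in $(x,t)$ and smooth inside each moved element $\tK=\Phi(K,t)$. There the chain rule gives
\begin{equation}\label{w}
w=\partial_tu+b^i\partial_i(X+u).
\end{equation}
Let $V_h=V_h(t)=\{\psi\circ\Phi^{-1}:\psi\in S_h\}$, with interpolation operator $\tI f=(I_h(f\circ\Phi))\circ\Phi^{-1}$. As $\Phi$ is uniformly bi-Lipschitz, the inverse inequalities between $L^p$ and $W^{1,q}$ norms hold in $V_h$, and $\tI$ is stable in $L^\infty$ and $W^{1,\infty}$ on each element.

\begin{lemma}\label{lem:space}
The element maps satisfy $|D^j(\Phi\circ F_K)|\le C_jh^{1-j}$ for $j\ge1$, and
\begin{equation}\label{I1}
u-\tI u=O_1(h\eps),\qquad w-\tI w=O_1(h\eps).
\end{equation}
For smooth $z$ we have, on $\tK$,
\begin{equation}\label{I2}
z-\tI z=O_1\big(h^3\|\nabla^3z\|_{L^\infty(\tK)}+h^{11/4}\|z\|_{W^{2,\infty}(\tK)}\big).
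\end{equation}
If $f$ is Lipschitz (scalar or matrix valued), $\varphi\in V_h$ and $\theta=\tI(f\varphi)-f\varphi$, then
\begin{equation}\label{I3}
\|\theta\|_{L^p(\tK)}+h\|\nabla\theta\|_{L^p(\tK)}\le Ch\|\nabla f\|_{L^\infty(\tK)}\|\varphi\|_{L^p(\tK)},\qquad1\le p\le\infty .
\end{equation}
Finally, for continuous $f:M\to\R^m$,
\begin{equation}\label{I4}
\|f\|_\infty\le C\|f-\tI f\|_\infty+C\sup_{0\ne\psi\in V_h}\frac{(f,\psi)}{\|\psi\|_{L^1}} .
\end{equation}
\end{lemma}

\begin{proof}
We differentiate in the coordinates given by $F_K$. Since $X_h=I_hX+I_he$, we have $|D^jX_h|\le C(1+h^{-j}\eps)$. Thus $D^jX_h$ is bounded for $j<k$, is $O(h^{-k}\eps)$ for $j=k$, and vanishes for $j>k$. For a smooth function $f$, each term in the chain rule for $D^j[f(X_h)]$ contains at most $\lfloor j/k\rfloor$ factors $D^kX_h$. Hence
\begin{equation}\label{chain}
|D^j[f(X_h)]|\le C_j(h^{-k}\eps)^{\lfloor j/k\rfloor},\qquad\text{where }1\le h^{-k}\eps\le h^{-1/4}.
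\end{equation}
With $f=\pi$ this proves the first assertion. It also bounds the second and third derivatives of $\Phi\circ F_K$ by $Ch^{-1/4}$, which gives \eqref{I2} because interpolation reproduces quadratic polynomials.

The functions $U$ and $H\circ\Phi$ are of the form $f(X_h)$, and $\lfloor(k+1)/k\rfloor=1$. Their interpolation errors are therefore $O_1(h^{k+1}h^{-k}\eps)$. This proves \eqref{I1}, since $w+H\in V_h$.

In \eqref{I3}, subtracting a constant from $f$ does not change $\theta$. So we may assume $f=O_1(h\|\nabla f\|_{L^\infty(\tK)})$ on $\tK$, and the bound follows from the inverse inequalities.

It suffices to prove \eqref{I4} for $f\in V_h$. Let $S$ be the supremum, fix $x\in M$, and put $\omega=\exp(-\dist(\cdot,x)/(Rh))$ with $R\ge1$. The choice $\psi=\tI(\omega f)$ and \eqref{I3} give
\[
\int_M\omega|f|^2\le CS\int_M\omega|f|+CR^{-1}\int_M\omega|f|^2 .
\]
For a fixed large $R$ we obtain $h^d|f(x)|^2\le C\int_M\omega|f|^2\le CS^2\int_M\omega\le CS^2h^d$.
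\end{proof}

In particular, \eqref{I1} and the inverse inequality imply
\begin{equation}\label{usigma}
\|u\|_\infty\le h\sigma,\qquad\|\nabla u\|_\infty\le C\sigma .
\end{equation}

\subsection{The error equation}
For a normal field $u$ and a Lipschitz map $\varphi:M\to\R^m$, let
\[
a(u,\varphi)=\int_M\Big[g^{ij}\partial_iu\cdot\partial_j\varphi+\big((2A^{ij}-g^{ij}H)\cdot u\big)\,\partial_iX\cdot\partial_j\varphi-(H\cdot u)(H\cdot\varphi)\Big]\dd\mu .
\]

\begin{lemma}\label{lem:eq}
With $q=|u|^2+|\nabla u|^2$, we have
\begin{equation}\label{err}
(w,\varphi)+a(u,\varphi)=\cR(\varphi)\qquad\forall\,\varphi\in V_h,
\end{equation}
where
\begin{equation}\label{R0}
|\cR(\varphi)|\le C\int_M\big[q(|\varphi|+|\nabla\varphi|)+(|u|+q)|w||\varphi|\big].
\end{equation}
For a Lipschitz normal field $z$ and a Lipschitz vector field $\xi$ on $M$,
\begin{align}
a(u,z)&=\int_M\big[\nabla^\perp u:\nabla^\perp z-(A^{ij}\cdot u)(A_{ij}\cdot z)\big]\dd\mu,\label{anor}\\
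a(u,\xi^i\partial_iX)&=\int_M\xi^i\,H\cdot\partial_iu\dd\mu .\label{atan}
\end{align}
\end{lemma}

\begin{proof}
The integrals in \eqref{fem} are invariant under the change of variables $\Phi$. We may therefore replace $X_h$, $\partial_tX_h$, $\psi$ by $X+u$, $H+w$, $\varphi$. By \eqref{normal}, the metric of $X+u$ is $\bar g_{ij}=g_{ij}-2A_{ij}\cdot u+\partial_iu\cdot\partial_ju$. Its area element is $J\dd\mu$, where
\[
J=1-H\cdot u+O(q),\qquad J\bar g^{ij}=g^{ij}+(2A^{ij}-g^{ij}H)\cdot u+O(q).
\]
We insert these expansions and subtract $(H,\varphi)+\int_Mg^{ij}\partial_iX\cdot\partial_j\varphi\dd\mu=0$. This gives \eqref{err} and \eqref{R0}. Identity \eqref{anor} follows from \eqref{normal}, applied to $u$ and $z$.

For $\varphi=\xi^l\partial_lX$ we have $\partial_j\varphi=(\nabla_j\xi^l)\partial_lX+\xi^lA_{jl}$, so that
\[
a(u,\varphi)=\int_M\big[(A^{jl}\cdot u)\nabla_j\xi_l+\xi_l\,A^{jl}\cdot\partial_ju-(H\cdot u)\nabla_j\xi^j\big]\dd\mu .
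\]
Integrating the first and last terms by parts, and using the Codazzi equation $\nabla_j^\perp A^{jl}=g^{lj}\nabla_j^\perp H$, we obtain \eqref{atan}.
\end{proof}

Identities \eqref{anor} and \eqref{atan} express the classical linearization of the mean curvature vector. The point of \eqref{atan} is that it contains no derivative of $\xi$. A related identity for tangential test functions is used in \cite{YL}.

\subsection{Estimation of the velocity}

\begin{lemma}\label{lem:vel}
We have
\begin{gather}
h\|w\|_\infty+\|Pw\|_\infty+\|b\|_\infty\le C\sigma,\label{vel}\\
\|Q(w-\partial_tu)\|_\infty\le C\sigma^2,\qquad|\cR(\varphi)|\le C\sigma^2\|\varphi\|_{W^{1,1}} .\label{R}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{err}, \eqref{R0}, \eqref{usigma}, \eqref{boot2} and the inverse inequality,
\[
|(w,\psi)|\le C\big(h^{-1}\sigma+h\sigma\|w\|_\infty\big)\|\psi\|_{L^1}\qquad\forall\,\psi\in V_h .
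\]
Now \eqref{I4} and \eqref{I1} give $\|w\|_\infty\le Ch^{-1}\sigma$. Substituting this into \eqref{R0} proves the bound for $\cR$.

For $\psi\in V_h$, write $P\psi=\xi^i\partial_iX$ and $\theta=\tI(P\psi)-P\psi$. Testing \eqref{err} with $\tI(P\psi)$ and using \eqref{atan}, we find
\begin{equation}\label{tang}
(Pw,\psi)=-(w,\theta)-a(u,\theta)-\int_M\xi^i\,H\cdot\partial_iu\dd\mu+\cR(\tI(P\psi)).
\end{equation}
By \eqref{I3}, $\|\theta\|_{L^1}+h\|\nabla\theta\|_{L^1}\le Ch\|\psi\|_{L^1}$. Hence each term on the right is at most $C\sigma\|\psi\|_{L^1}$. Furthermore, \eqref{I1} and \eqref{I3} give
\[
\|Pw-\tI(Pw)\|_\infty\le Ch\eps+Ch\|w\|_\infty\le C\sigma .
\]
So $\|Pw\|_\infty\le C\sigma$ by \eqref{I4}. Finally, \eqref{w} and \eqref{normal} yield
\[
Pw=b^i\partial_iX+O\big(|u|(1+|b|)\big),\qquad Q(w-\partial_tu)=b^iQ\partial_iu ,
\]
which imply the remaining two bounds.
\end{proof}

\subsection{Error estimation}
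The following key lemma is proved in Section \ref{s:key}.

\begin{lemma}\label{lem:key}
For $0\le t<t^*$ we have $\|u(t)\|_\infty\le Ch\,\eps(t)$.
\end{lemma}

The lemma says that $\sigma\le C\eps$. By \eqref{vel}, it follows that
\[
\dist(\Phi(p,t),p)\le Ch^{k+1}+C\int_0^t\eps(s)\dd s .
\]
Since $e=U+(X\circ\Phi-X)$, we obtain
\begin{equation}\label{gron}
\|e(t)\|_\infty\le Ch\,\eps(t)+C\int_0^t\eps(s)\dd s .
\end{equation}
The right-hand side is nondecreasing in $t$. So $\eps(t)\le Ch^k+C\int_0^t\eps(s)\dd s$ for small $h$, and Gronwall's inequality gives
\begin{equation}\label{final}
\sigma(t)\le C\eps(t)\le Ch^k\le\tfrac12h^{k-1/4},\qquad t<t^*.
\end{equation}
By \eqref{grade}, the solution stays in a compact set of regular maps, so it extends to $t^*$ and beyond. If $t^*<T$, then \eqref{final} and continuity contradict the definition of $t^*$. Hence $t^*=T$.

Estimate \eqref{E1} now follows from \eqref{gron} and \eqref{grade}, and \eqref{E3} follows from \eqref{usigma}. Estimate \eqref{E2} follows from \eqref{vel}, $P\partial_tX=0$ and
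\begin{equation}\label{et}
\partial_te=w\circ\Phi+(H\circ\Phi-H)=w\circ\Phi+O(|e|).
\end{equation}
This proves Theorem \ref{T1}.\qed

\subsection{A consequence for the linearly implicit scheme}
Dziuk's fully discrete method is $\mathbf M(\mathbf x^\nu)(\mathbf x^{\nu+1}-\mathbf x^\nu)/\tau+\mathbf A(\mathbf x^\nu)\mathbf x^{\nu+1}=0$. The argument above covers step sizes for which its first-order time error matches the spatial error in \eqref{E3}.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{T1} there is $\kappa\in(0,1]$ such that, for $\tau\le\kappa h^{k+1}$ and small $h$, the piecewise linear interpolant in time of the fully discrete solution satisfies \eqref{E1} and \eqref{E3}.
\end{corollary}

\begin{proof}
Let $X_h$ be this interpolant, and define $\eps,\sigma,t^*$ as before. Let $v\in S_h$ be its velocity on the step starting at $t_\nu=\nu\tau<t^*$. At time $t_\nu$, with derivatives from the right, \eqref{err} holds with an additional term bounded by $C\tau\|\nabla v\|_\infty\|\nabla\varphi\|_{L^1}$. Here $\|\nabla v\|_\infty\le C(1+h^{-1}\|w\|_\infty)$. Since $\tau h^{-2}\le h$, the first step in the proof of Lemma \ref{lem:vel} still gives $\|w(t_\nu)\|_\infty\le Ch^{-1}\sigma$. Hence $\|v\|_\infty\le C$ and
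\[
\tau\|\nabla v\|_\infty\le C\tau(1+h^{-2}\sigma)\le C\tau h^{-k}\sigma\le C\kappa h\sigma .
\]
So $g_h$ changes by $O(\kappa h\sigma)$ during the step, and \eqref{fem} holds throughout the step up to a defect bounded by $C\kappa h\sigma\|\psi\|_{W^{1,1}}$.

Lemma \ref{lem:vel} remains valid, with $\sigma^2+\kappa h\sigma$ in the bound for $\cR$. Section \ref{s:key} uses $\cR$ only through \eqref{hyp}, so it applies with $\eps+\kappa\sigma$ in place of $\eps$. This gives $\sigma\le C(\eps+\kappa\sigma)$, hence $\sigma\le C\eps$ for small $\kappa$. The rest of the proof is unchanged.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{s:key}

Fix $t_0<t^*$, and put $\eps=\eps(t_0)$, $Z=M\times[0,t_0]$ and $G=|\nabla u|+h|w|$. By Section \ref{s:proof}, $\|u(0)\|_\infty\le Ch\eps$, and on $Z$
\begin{equation}\label{hyp}
\begin{gathered}
|u|\le h^{k+3/4}\le\eps,\qquad G\le Ch^{k-1/4},\\
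|Q(w-\partial_tu)|\le Ch\eps,\qquad|\cR(\varphi)|\le Ch\eps\|\varphi\|_{W^{1,1}} .
\end{gathered}
\end{equation}
We first bound $u$ by a local average of $hG$. We then bound $G$ by $u/r$, on average over a larger scale $r=Rh$. For large $R$ the two estimates close.

\subsection{Weights}
For $\zeta=(x,t)$ and $\zeta'=(x',t')$, let
\[
\varrho(\zeta,\zeta')=\big(\dist(x,x')^2+|t-t'|\big)^{1/2},\qquad
\omega_r(\zeta,\zeta')=r\big(r^2+\varrho(\zeta,\zeta')^2\big)^{-(d+3)/2}.
\]
Then $\varrho$ is a metric whose balls of radius $\ell$ have measure at most $C\ell^{d+2}$. For $h\le r\le1$, direct calculation gives, in either variable,
\begin{equation}\label{W1}
\int_Z\omega_r\le C,\quad\int_M\omega_r\le Cr^{-2},\quad r|\nabla\omega_r|+r^2|\partial_t\omega_r|\le C\omega_r,\quad\omega_h\le(r/h)^{d+2}\omega_r .
\end{equation}
In particular, $\omega_r$ varies by a bounded factor on each element. Moreover,
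\begin{equation}\label{W2}
\int_Z\omega_r(\zeta_0,\zeta)\,\omega_h(\zeta,\zeta')\dd\zeta\le C\omega_r(\zeta_0,\zeta').
\end{equation}
To see this, put $\ell=r+\varrho(\zeta_0,\zeta')$. Where $\varrho(\zeta,\zeta')\le\ell/2$, the first factor is at most $Cr\ell^{-d-3}$. Elsewhere the second factor is at most $Ch\ell^{-d-3}\le Cr\ell^{-d-3}$. In both cases the other factor has bounded integral.

\subsection{A pointwise estimate by duality}

\begin{proposition}\label{P1}
For every $\zeta_1=(x_1,t_1)\in Z$,
\[
|u(\zeta_1)|\le Ch\int_Z\omega_h(\zeta_1,\cdot)\,G+Ch\eps .
\]
\end{proposition}

\begin{proof}
Let $\tK$ be an element containing $x_1$ at time $t_1$. There is a smooth scalar function $\eta$, supported in the interior of $\tK$, with
\[
\int_M\eta\varphi\dd\mu=\varphi(x_1)\quad\forall\,\varphi\in V_h(t_1),\qquad|\nabla^j\eta|\le C_jh^{-d-j}.
\]
Indeed, on $\widehat K$ point evaluation of polynomials is represented by a fixed bump function times a polynomial. We transport this function to $\tK$, divide by the Jacobian, and use the first assertion of Lemma \ref{lem:space}.

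For a unit vector $v\in\R^m$, let $z$ be the smooth normal field on $M\times[0,t_1]$ solving the backward parabolic problem
\[
Q\partial_tz+\Delta^\perp z+(A^{ij}\cdot z)A_{ij}-|H|^2z=0,\qquad z(t_1)=\eta\,Qv .
\]
With $L=h+\varrho(\zeta_1,\cdot)$, we claim that
\begin{equation}\label{green}
\|z(t)\|_{L^1}\le C,\qquad|\nabla^jz|\le CL^{-d-j}\quad(0\le j\le3).
\end{equation}
For $s>0$, the function $f=(|z|^2+s)^{1/2}$ satisfies $\partial_tf+\Delta_gf\ge-Cf$. Integrating over $M$, applying Gronwall's inequality and letting $s\to0$ gives the $L^1$ bound.

In a local normal frame, $z$ solves a parabolic system with smooth coefficients and scalar principal part. The classical local regularity estimates for such systems \cite[Chapters IV and VII]{LSU}, rescaled to a cylinder of small radius $\ell$, state that
\[
\sum_{j\le3}\ell^j|\nabla^jz(x,t)|\le C\ell^{-d}\sup_{t\le s\le t_1}\|z(s)\|_{L^1}+C\sum_{j\le4}\ell^j\|\nabla^jz(t_1)\|_{L^\infty(B_\ell(x))},
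\]
where the last sum can be omitted if $t+\ell^2\le t_1$. If $L(x,t)$ is at most a fixed large multiple of $h$, we take $\ell=h$. Otherwise we take for $\ell$ a fixed small multiple of $L(x,t)$; then either $t+\ell^2\le t_1$, or $B_\ell(x)$ misses $\tK$. This proves \eqref{green}.

By \eqref{anor} and the equation for $z$, we have $\frac{\mathrm d}{\mathrm dt}(u,z)=(\partial_tu,z)+a(u,z)$. By \eqref{I1}, $(u,z)(t_1)=v\cdot u(\zeta_1)+O(h\eps)$, while $(u,z)(0)=O(h\eps)$. Since $z$ is normal, \eqref{hyp} lets us replace $\partial_tu$ by $w$ at the cost of $O(h\eps)$. With $\theta=z-\tI z$, equation \eqref{err} then gives
\[
v\cdot u(\zeta_1)=\int_0^{t_1}\big[(w,\theta)+a(u,\theta)+\cR(\tI z)\big]\dd t+O(h\eps).
\]
The term with $\cR$ contributes at most $Ch\eps\int_ZL^{-d-1}\le Ch\eps$. By \eqref{I2} and \eqref{green},
\[
\theta=O_1\big(h^2\omega_h(\zeta_1,\cdot)+h^{11/4}L^{-d-2}\big).
\]
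Since $\int_ZL^{-d-2}\le C|\log h|$, the other two terms contribute, by \eqref{hyp}, at most
\[
C\int_Z(G+|u|)\big(h\,\omega_h+h^{7/4}L^{-d-2}\big)
\le Ch\int_Z\omega_hG+Ch^{k+7/4}+Ch^{k+3/2}|\log h| .
\]
The last two terms are bounded by $Ch^{k+1}\le Ch\eps$.
\end{proof}

\subsection{A weighted energy estimate}
Fix $\zeta_0\in Z$. Let $r=Rh\le1$, $\omega=\omega_r(\zeta_0,\cdot)$ and $\|f\|_\omega^2=\int_Z\omega|f|^2$. In this subsection the constants are independent of $R\ge1$ and $\zeta_0$.

\begin{proposition}\label{P2}
If $R$ is sufficiently large, then $\|G\|_\omega\le CE$, where $E=r^{-1}\|u\|_\omega+\eps$.
\end{proposition}

\begin{proof}
For $f=u$ and $f=w$, let
\[
\theta_f=\tI(\omega f)-\omega f=\big[\tI(\omega\tI f)-\omega\tI f\big]-\omega(f-\tI f).
\]
By \eqref{I3}, \eqref{I1} and \eqref{W1},
\begin{equation}\label{thetaf}
\|\omega^{-1}\theta_f\|_\omega+h\|\omega^{-1}\nabla\theta_f\|_\omega\le C\big(R^{-1}\|f\|_\omega+h\eps\big).
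\end{equation}

First test \eqref{err} with $\varphi=\tI(\omega w)$ and integrate in time. The inverse inequality gives $\|\omega^{-1}(|\varphi|+|\nabla\varphi|)\|_\omega\le Ch^{-1}(\|w\|_\omega+h\eps)$. Using \eqref{hyp} and \eqref{thetaf}, we get
\[
\|w\|_\omega^2\le C\|w\|_\omega\big(R^{-1}\|w\|_\omega+h\eps\big)+Ch^{-1}\big(\|\nabla u\|_\omega+\eps\big)\big(\|w\|_\omega+h\eps\big).
\]
For large $R$ this implies
\begin{equation}\label{ww}
h\|w\|_\omega\le C\big(\|\nabla u\|_\omega+\eps\big).
\end{equation}

Next test \eqref{err} with $\tI(\omega u)$, to obtain
\begin{equation}\label{cacc}
\int_0^{t_0}\big[(w,\omega u)+a(u,\omega u)\big]\dd t=\int_0^{t_0}\big[\cR(\omega u+\theta_u)-(w,\theta_u)-a(u,\theta_u)\big]\dd t .
\end{equation}
For $f=u$ the right-hand side of \eqref{thetaf} equals $ChE$. Also, $\int_0^{t_0}\|\omega u+\theta_u\|_{W^{1,1}}\dd t\le C(\|\nabla u\|_\omega+E)$. So, by \eqref{hyp} and \eqref{ww}, the right-hand side of \eqref{cacc} is at most $C(\|\nabla u\|_\omega+E)E$.

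On the left we replace $w$ by $\partial_tu$, using \eqref{hyp}, and integrate by parts in time. By \eqref{W1} and $\|u(0)\|_\infty\le Ch\eps$,
\[
\int_0^{t_0}(w,\omega u)\dd t\ge-\frac12\int_M\omega|u|^2\dd\mu\Big|_{t=0}-Cr^{-2}\|u\|_\omega^2-Ch\eps\|u\|_\omega\ge-CE^2 .
\]
The definition of $a$ gives
\[
\int_0^{t_0}a(u,\omega u)\dd t\ge\|\nabla u\|_\omega^2-C(\|\nabla u\|_\omega+E)E .
\]
Hence $\|\nabla u\|_\omega\le CE$, and \eqref{ww} completes the proof.
\end{proof}

We now combine the two propositions. Proposition \ref{P1} and the Cauchy--Schwarz inequality give
\[
|u(\zeta)|^2\le Ch^2\int_Z\omega_h(\zeta,\cdot)G^2+Ch^2\eps^2 .
\]
Multiplying by $\omega(\zeta)$, integrating and using \eqref{W2}, we obtain $\|u\|_\omega\le Ch(\|G\|_\omega+\eps)$. Proposition \ref{P2} then yields
\[
\|G\|_\omega\le CR^{-1}\|G\|_\omega+C\eps .
\]
We fix $R$, independently of $h$, so large that $\|G\|_\omega\le C\eps$. Finally, Proposition \ref{P1} at $\zeta_0$ and \eqref{W1} give
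\[
|u(\zeta_0)|\le CR^{d+2}h\|G\|_\omega+Ch\eps\le CR^{d+2}h\eps .
\]
Since $\zeta_0\in Z$ is arbitrary and $R$ is fixed, Lemma \ref{lem:key} follows.\qed

\section{Proof of Theorem \ref{T2}}\label{s:lower}

All estimates of Section \ref{s:proof} now hold with $\sigma\le Ch^k$. In particular,
\[
u=O_1(h^{k+1}),\qquad w=O(h^{k-1}),\qquad Pw=O(h^k),\qquad|\cR(\varphi)|\le Ch^{2k}\|\varphi\|_{W^{1,1}} .
\]
In charts $\Phi-{\rm id}=O_1(h^k)$, so the Jacobian of $\Phi$ is $1+O(h^{k-1})$. The derivative of $y\mapsto y-X(\pi(y,t),t)$ at $X(p,t)$ is $Q(p,t)$, and Taylor's formula gives
\begin{equation}\label{UQe}
U=Qe+O_1(h^{2k}).
\end{equation}

Let $\psi\in S_h$ be independent of time, and let $\tilde\psi=\psi\circ\Phi^{-1}\in V_h$. By \eqref{et} and the change of variables $\Phi$,
\[
\frac{\mathrm d}{\mathrm dt}(Pe,\psi)=(Pw,\tilde\psi)+O\big(\|e\|_\infty+h^{2k-1}\big)\|\psi\|_{L^1}.
\]
Using \eqref{E1} and $2k-1\ge k+1$, we obtain
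\begin{equation}\label{drift}
(Pe,\psi)(t)=\int_0^t(Pw,\tilde\psi)\dd s+O\big(t^2h^k+h^{k+1}\big)\|\psi\|_{L^1}.
\end{equation}
We shall construct $\psi$ for which the integrand is of size $h^k$ and, up to a time derivative, has a sign.

\subsection{The height function near $p_0$}
Let $0<\delta<1$, and assume that $\gamma=\delta+t+h/\delta$ is small. Until $\delta$ is fixed, all constants are independent of it. We consider elements $K$ that meet $B_{3\delta}(p_0)$, and use the coordinate $y\in h\widehat K$ on them.

Set $L_K=P(p_0,0)D\Lambda_K:\R^d\to T_{p_0}\Gamma^0$. The edges of the flat simplex are chords of $\Gamma^0$ near $p_0$. Hence both $D\Lambda_K$ and $DF_K$ equal $L_K+O(\gamma)$, and $L_K$, $L_K^{-1}$ are uniformly bounded. With $\widehat I$ denoting interpolation on $h\widehat K$, let
\[
\rho_K(y)=n_0\,(\widehat I-1)\big[\cC(L_Ky)\big].
\]
Since $X(\cdot,0)\circ F_K=\pi^0\circ\Lambda_K$ and $Q=n_0n_0^T+O_1(\gamma)$, Taylor's formula gives
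\[
Q(I_hX-X)=\rho_K+O_1(\gamma h^{k+1}).
\]
This function vanishes at the nodes. Also $(1-I_h)(QI_he)=O_1((t+h)h^{k+1})$, by \eqref{E1} and by \eqref{I3} on the unmoved mesh. Inserting $e=I_he+(I_hX-X)$ into \eqref{UQe}, we find
\begin{equation}\label{Uexp}
U-I_hU=\rho_K+O_1(\gamma h^{k+1})\quad\text{on }K .
\end{equation}
Up to this error, $U$ is therefore a polynomial of degree $k+1$ with leading part $-n_0\cC(L_Ky)\not\equiv0$. By scaling and the equivalence of norms on polynomials, for small $\gamma$,
\begin{equation}\label{ellow}
\|u\|_{L^2(\tK)}^2\ge ch^{2k+2+d},\qquad\|\nabla u\|_{L^2(\tK)}^2\ge ch^{2k+d}.
\end{equation}
Once $\delta$ is fixed, summation over these elements gives \eqref{L1}.

\subsection{The test function}
At $(p_0,0)$ write $A(v,v')=(v\cdot Bv')\,n_0$, where $B$ is symmetric and invertible on $T_{p_0}\Gamma^0$. The polynomial vector field $\cP=\frac1{k+1}B^{-1}\nabla\cC$ is homogeneous of degree $k$. For tangent vectors $v,v'$ we have $(\partial_vP)v'=A(v,v')$. So Euler's identity gives, at $(p_0,0)$,
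\begin{equation}\label{euler}
(\partial_vP)\,\cP(v)=\cC(v)\,n_0 .
\end{equation}
Let $\Xi(x)=\cP\big(P(p_0,0)(x-p_0)\big)$ for $x\in\Gamma^0$. Let $I_h'$ be Lagrange interpolation of degree $k-1\ge1$. Choose a cut-off function $0\le\chi\le1$, equal to $1$ on $B_\delta(p_0)$ and supported in $B_{2\delta}(p_0)$, with $|\nabla\chi|\le C/\delta$. Define
\[
\psi_0=h^{-k}(I_h\Xi-I_h'\Xi)\in S_h,\qquad\psi=I_h(\chi\psi_0).
\]
Both functions are uniformly bounded, because both interpolation errors of $\Xi$ are $O(h^k)$.

Let $\chi_K$ be the value of $\chi$ at a point of $K$. On $K$, the derivatives of $\cP$ of order less than $k$ are evaluated at arguments of size $O(\gamma)$, and $D^kI_h\Xi=D^k\Xi+O(h)$. Therefore
\[
\psi=\chi_Kh^{-k}\cP(L_Ky)+q_K(y)+O_1(\gamma),\qquad
P\circ\Phi=P_K+\partial_{L_Ky}P(p_0,0)+O_1(\gamma h),
\]
where $q_K$ is a polynomial of degree at most $k-1$ and $P_K$ is a constant matrix. Interpolation reproduces $P_K\psi$ and $(\partial_{L_Ky}P)q_K$. By \eqref{euler}, the function $\theta=\tI(P\tilde\psi)-P\tilde\psi$ thus satisfies
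\[
\theta\circ\Phi=\chi_Kh^{-k}\rho_K+O_1(\gamma h)\quad\text{on }K.
\]
We compare this with \eqref{Uexp}. Since $\chi-\chi_K=O_1(\gamma)$ on $\tK$, we arrive at
\begin{equation}\label{match}
\theta=h^{-k}\big(\chi u-\tI(\chi u)\big)+O_1(\gamma h).
\end{equation}
All terms here are supported in a set of measure at most $C\delta^d$.

\subsection{The lower bound in $L^2$}
We insert \eqref{match} into \eqref{tang}, and use \eqref{err} with $\varphi=\tI(\chi u)$. Since $H(p_0,0)=0$, we have $|H|\le C\gamma$ on the support of $\tilde\psi$. So the term containing $H$, the two terms containing $\cR$, and the contribution of the remainder in \eqref{match} are all $O(\gamma\delta^dh^k)$. It follows that
\begin{align*}
-(Pw,\tilde\psi)&=h^{-k}\big[(w,\chi u)+a(u,\chi u)\big]+O(\gamma\delta^dh^k)\\
&=h^{-k}\Big[\frac12\frac{\mathrm d}{\mathrm dt}\int_M\chi|u|^2\dd\mu+\int_M\chi|\nabla u|^2\dd\mu\Big]+O(\gamma\delta^dh^k).
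\end{align*}
The second line uses \eqref{R} and $|u||\nabla u||\nabla\chi|\le C\gamma h^{2k}$. We have $\int_M\chi|u|^2\le C\delta^dh^{2k+2}$, and $\int_M\chi|\nabla u|^2\ge c_0\delta^dh^{2k}$ by \eqref{ellow}. Hence \eqref{drift} gives
\[
-(Pe,\psi)(t)\ge\delta^dh^k\big[(c_0-C\gamma)t-Ch\big].
\]
We now fix $\delta$, and then $T_0$ and $h_0$, so small that \eqref{ellow} holds and $C\gamma\le c_0/2$. Then $\|e(t)\|_{L^2}\ge(ct-Ch)h^k$. Also $\|e\|_{L^2}\ge\|U\|_{L^2}\ge ch^{k+1}$ by \eqref{L1}. A convex combination of these two inequalities is the first bound in \eqref{L2}.

\subsection{The lower bound in $H^1$}
Let $\psi\in S_h$ now be arbitrary. On each element, split $\tilde\psi$ into its mean value and a remainder. Applying \eqref{I2} to $P$ times the mean, and \eqref{I3} to the remainder, shows that $\theta=\tI(P\tilde\psi)-P\tilde\psi$ satisfies
\[
\|\theta\|_{L^1}+h\|\nabla\theta\|_{L^1}\le Ch^2\|\psi\|_{W^{1,1}} .
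\]
After an integration by parts in the term containing $H$, identity \eqref{tang} therefore gives $|(Pw,\tilde\psi)|\le Ch^{k+1}\|\psi\|_{W^{1,1}}$.

Fix $t$ and take $\psi=I_he(t)$ in \eqref{drift}. By \eqref{UQe} and \eqref{E3}, $Pe(t)=\psi+O(h^{k+1})$. Hence
\[
\|\psi\|_{L^2}^2\le Cth^{k+1}\|\psi\|_{H^1}+C\big(t^2h^k+h^{k+1}\big)\|\psi\|_{L^2}.
\]
Suppose that $C_1h\le t\le T_0$, with $C_1$ large and $T_0$ decreased if necessary. Then $\|\psi\|_{L^2}\ge cth^k$, so the last term can be absorbed, and $\|\psi\|_{H^1}\ge cth^{k-1}$. As $\|e-I_he\|_{H^1}\le Ch^k$, the second bound in \eqref{L2} follows for these $t$. For $t\le C_1h$ it follows from \eqref{UQe} and \eqref{L1}, which give $\|e\|_{H^1}\ge ch^k$.\qed

\section{Proof of Theorem \ref{T3}}\label{s:k1}

For $k=d=1$, consider a vertex $x$ with neighbours $x_\mp$, edge lengths $\ell_\mp$ and oriented unit tangents $\mathbf t_\mp$. Equation \eqref{fem} reads
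\begin{equation}\label{poly}
\frac{\ell_-}6(2\dot x+\dot x_-)+\frac{\ell_+}6(2\dot x+\dot x_+)=\mathbf t_+-\mathbf t_- .
\end{equation}
Write $\mathbf n_s=(\cos s,\sin s)$ and $\mathbf t_s=(-\sin s,\cos s)$. Let $h=\pi/N$ with $N\in\mathbb N$, and let $\delta>0$ be small and fixed. As initial vertices take $x_1=\mathbf n_{\delta h}$, $x_2=\mathbf n_{h/3}$, and their images under the group generated by the reflections in $\R\mathbf n_0$ and $\R\mathbf n_h$. All edge lengths are comparable to $h$, so this is a standard family.

By uniqueness, the solution keeps these symmetries. Introduce $\lambda=(\lambda_0,\lambda_1,\lambda_2)$, $\vartheta$, $a_i$ and $b_i$ by
\begin{gather*}
x_1\cdot\mathbf t_0=h\lambda_0,\qquad x_2-x_1=h\lambda_1\mathbf t_{h\vartheta},\qquad x_2\cdot\mathbf t_h=-h\lambda_2,\\
\dot x_1=-a_1\mathbf n_0+hb_1\mathbf t_0,\qquad\dot x_2=-a_2\mathbf n_h+hb_2\mathbf t_h .
\end{gather*}
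The three edges meeting $x_1$ or $x_2$ have lengths $2h\lambda_0$, $h\lambda_1$, $2h\lambda_2$ and tangents $\mathbf t_0$, $\mathbf t_{h\vartheta}$, $\mathbf t_h$.

We take the $\mathbf n_0,\mathbf t_0$ components of \eqref{poly} at $x_1$ and the $\mathbf n_h,\mathbf t_h$ components at $x_2$. We divide the normal components by $h$ and the tangential ones by $h^2$. Up to $O(h^2)$ in the coefficients and right-hand sides, the result is
\begin{align*}
6\lambda_0a_1+\lambda_1(2a_1+a_2)&=6\vartheta,&
2\lambda_0b_1+\lambda_1(2b_1+b_2-a_2)&=-3\vartheta^2,\\
6\lambda_2a_2+\lambda_1(a_1+2a_2)&=6(1-\vartheta),&
2\lambda_2b_2+\lambda_1(b_1+2b_2+a_1)&=3(1-\vartheta)^2 .
\end{align*}
At $\lambda^*=(0,\frac13,\frac23)$ this linear system is invertible and gives
\[
a_1=10\vartheta-\tfrac23,\qquad a_2=\tfrac43-2\vartheta,\qquad a_2-a_1=-12\big(\vartheta-\tfrac16\big).
\]
If also $\vartheta=\frac16$, then $a_1=a_2=1$, $2b_1+b_2=\frac34$ and $b_1+6b_2=\frac{21}4$. Hence $b_1=-\frac3{44}$.

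Near $(\lambda^*,\frac16)$, the $a_i$ and $b_i$ are thus bounded smooth functions of $(\lambda,\vartheta,h)$. Differentiating the definitions of $\lambda$ and $\vartheta$ gives
\[
\dot\lambda_0=b_1,\qquad\dot\lambda_1=O(1),\qquad\dot\lambda_2=-b_2,\qquad h^2\lambda_1\dot\vartheta=a_2-a_1+O(h^2).
\]
Choose first $\beta>0$ and then $\beta'>0$ small. For all small $h$, in the box $|\vartheta-\frac16|\le\beta$, $|\lambda-\lambda^*|\le\beta'$ we then have $|\dot\lambda|\le C$ and $\dot\lambda_0\le-\frac1{20}$. Moreover, $\dot\vartheta$ points strictly inwards on the faces $|\vartheta-\frac16|=\beta$. These choices do not depend on $\delta$.

Initially $(\lambda,\vartheta)=(\lambda^*,\frac16)+O(\delta+h^2)$ and $0<\lambda_0\le\delta$. For small $\delta<T/20$ and small $h$, the solution therefore cannot leave the box before time $20\delta$. Consequently $\lambda_0$ reaches zero no later than $20\delta<T$.\qed

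\section{Concluding remarks}

For $k\ge2$, Dziuk's method approximates the shape of the surface with the full interpolation order $k+1$. The flow map loses at most one order, and Theorem \ref{T2} shows that this loss does occur. It is caused by a tangential drift of the nodes, which oscillates on the scale of the mesh.

Some questions are not settled here. The lower bound uses a zero of the mean curvature, and we have not excluded better rates for special surfaces such as the sphere. Theorem \ref{T3} concerns curves and the consistent mass matrix. It shows that Theorem \ref{T1} does not extend to $k=1$ as stated, but it does not rule out convergence of linear elements on special meshes or for short times. Finally, the step size condition in Corollary \ref{cor} is stronger than that in \cite{BL24}, and we have not studied larger steps.

\end{document}
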